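\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{cleveref}
\numberwithin{equation}{section}

\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathbb H}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\arcosh}{\operatorname{arcosh}}

\begin{document}

\title[Small eigenvalues of flat bundles]
{Small eigenvalues of flat bundles over hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplacian of a flat unitary bundle of rank $n$
over a closed orientable hyperbolic surface of genus $g$
has at most $(2g-2)n$ eigenvalues in $[0,1/4]$.
This bound is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Laplacians with coefficients in flat bundles arise from Aharonov--Bohm potentials,
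from finite coverings, and in the theory of Selberg zeta functions.
Let $S=\Gamma\backslash\H$ be a closed orientable hyperbolic surface of genus $g$,
and let $E\to S$ be the flat bundle associated with a representation $\Gamma\to U(n)$.
We write the eigenvalues of the Laplacian on sections of $E$, with multiplicity, as
\[ 0\le\lambda_0(E)\le\lambda_1(E)\le\dots \]
and call those in $[0,1/4]$ \emph{small}.

For the trivial line bundle, Buser \cite{Bu1,Bu2} found surfaces with $2g-2$ small eigenvalues
and showed that there are never more than $4g-2$.
Schmutz lowered the bound to $4g-4$ in \cite{S1} and to $2$ in genus two in \cite{S2}.
Their conjecture that $2g-2$ is the correct bound in every genus
was proved by Otal and Rosas \cite{OR},
who applied a Borsuk--Ulam argument of S\'evennec \cite{Se}
to the nodal domains of sums of eigenfunctions.

Bounds obtained by cutting $S$ into simply connected pieces carry over to flat bundles.
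For example, a decomposition into ideal triangles shows
that $E$ has at most $(4g-4)n$ small eigenvalues.
The nodal argument, in contrast, depends on the sign of a real valued function.
Applied to finite coverings of $S$, it gives the bound $(2g-2)n$ for permutation representations,
but not for their irreducible summands or for general unitary representations.
To our knowledge, it was open whether this bound holds in general, even for line bundles.
We show that it does.

\begin{thm}\label{main}
For any flat unitary bundle $E$ of rank $n$
over a closed orientable hyperbolic surface of genus $g$, we have
\[ \lambda_{(2g-2)n}(E)>1/4. \]
\end{thm}

On Buser's surfaces, the trivial bundle of rank $n$ and all flat bundles close to it
have $(2g-2)n$ eigenvalues near $0$.
Thus the bound is attained for all $g$ and $n$, also by irreducible bundles.
For coverings, we obtain relative and equivariant forms of the theorem of Otal and Rosas.

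\begin{cor}\label{cover}
Let $S'\to S$ be a connected covering of degree $d$. \\
1) The small eigenfunctions of $S'$ which are perpendicular to the functions lifted from $S$
span a space of dimension at most $(d-1)(2g-2)$. \\
2) If the covering is normal with group $G$,
then the sum of the small eigenspaces of $S'$ is isomorphic to a $G$-submodule of $\C[G]^{2g-2}$.
\end{cor}

The proof of \cref{main} does not involve nodal sets,
and for trivial $E$ it is a new proof of the conjecture of Buser and Schmutz.
We return to Buser's method and cut $S$ into simply connected pieces,
but we spend only one linear condition per area $2\pi$.
The first cut is along a lamination which is calibrated by a closed one-form,
as in the theory of best Lipschitz maps \cite{Th,GK,DU}.
Its complementary polygons satisfy inequalities of Jenkins--Serrin type (compare \cite{CR}),
and these allow us to cut further into ideal quadrilaterals.
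An Eisenstein series of Maass \cite{Ma} shows that one condition suffices
for a quadrilateral whose cross ratio lies in $[1/4,4]$.
Our procedure may also produce cross ratios up to $4.3$.
A packing argument in the manner of Fejes T\'oth \cite{FT}
provides such a quadrilateral with a neighbor that makes up the deficit.

The decimal constants below come from values of elementary functions
and of the Bessel function $K_1$.
The classical facts that we use are stated in \cref{app}.

\section{Calibrated laminations and admissible polygons}

A \emph{calibration} is a $1$-Lipschitz function $u\colon\H\to\R$
such that $u\circ\gamma-u$ is constant for each $\gamma\in\Gamma$.
A path is \emph{tight} if $u$ increases with unit speed along it.
Tight paths are geodesics, and the concatenation of two tight paths is tight.
Hence distinct complete tight geodesics are disjoint.
They form a closed $\Gamma$-invariant set $\tilde\cL(u)$
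which projects to a geodesic lamination $\cL(u)$ of $S$.

\begin{lem}\label{lamination}
There is a calibration $u$ such that all components of $S\setminus\cL(u)$ are ideal polygons.
\end{lem}

\begin{proof}
We first find $u$ with $\cL(u)\ne\emptyset$.
Fix a homomorphism $\alpha\ne0$ from $\Gamma$ to $\R$.
Among the functions with $u\circ\gamma=u+\alpha(\gamma)$,
choose one with the least Lipschitz constant, and scale so that this constant is $1$.
Suppose that no complete geodesic is tight.
By compactness, there are $L,\epsilon>0$ such that $u$ increases by at most $(1-\epsilon)L$
along any segment of length $L$.
Then $|\alpha(\gamma)|$ is at most $1-\epsilon$ times the translation length of $\gamma$.
Hence, for $o\in\H$, the function
$x\mapsto\inf_\gamma\{\alpha(\gamma)+(1-\epsilon)d(\gamma o,x)\}$
is a competitor with a smaller Lipschitz constant, a contradiction.

Now let $\cL=\cL(u)\ne\emptyset$,
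and suppose that a component of $S\setminus\cL$ is not simply connected.
Then it contains an essential simple closed curve.
We may assume that this curve is non-separating or has parts of $\cL$ on both sides,
since a side which misses $\cL$ contains a non-separating curve.
Let $\eta$ be a closed one-form dual to the curve, with support in $S\setminus\cL$,
and let $v$ be a primitive of its lift to $\H$.
Then $v$ is constant on each leaf of $\tilde\cL$, but not on $\tilde\cL$.
Hence there is a largest $t\ge0$ such that $u+tv$ is $1$-Lipschitz on $\tilde\cL$.
The function
\[ u'(z)=\inf\{u(x)+tv(x)+d(x,z)\mid x\in\tilde\cL\} \]
is a calibration which equals $u+tv$ on $\tilde\cL$.
Therefore $\cL\subseteq\cL(u')$.

By the maximality of $t$, there are $\epsilon_j\to0$ and $x_j,y_j\in\tilde\cL$ with
\[ d(x_j,y_j)-u'(y_j)+u'(x_j)<\epsilon_j(v(y_j)-v(x_j))\le\epsilon_j\|\eta\|_\infty|J_j|, \]
where $J_j$ is the part of the segment $[x_j,y_j]$ over the support of $\eta$.
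The left hand side is the mass of the non-negative measure $ds-du'$ on the segment.
Averaging over $J_j$, we find $z_j\in J_j$ such that the part of the segment
within distance $\epsilon_j^{-1/2}$ of $z_j$ has mass $O(\epsilon_j^{1/2})$.
Modulo $\Gamma$, a subsequence of these parts converges to a $u'$-tight geodesic
through a point outside $\tilde\cL$, and any finite end of this geodesic lies on $\tilde\cL$.
At such an end we could continue along a leaf and obtain a broken tight path.
Hence the geodesic is complete, and $\cL(u')\ne\cL$.

Strictly increasing sequences of geodesic laminations of $S$ are finite,
and simply connected complementary regions are ideal polygons
with finitely many sides \cite{CB}.
The lemma follows.
\end{proof}

Let $P$ be an ideal polygon with $2k\ge4$ sides,
labelled alternately as \emph{positive} and \emph{negative}.
Choose a horocycle at each vertex.
For a geodesic $c$ joining two vertices, we set $[c]=e^{\ell/2}$,
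where $\ell$ is the signed length of $c$ between the two horocycles; see \cite{Pe}.
Any $j\ge2$ sides of equal sign span an ideal $2j$-gon.
The \emph{weight} of this set of sides is the product of $[c]$ over its members,
divided by the product of $[c]$ over the other $j$ sides of the $2j$-gon.
It does not depend on the horocycles.
We write $I(P)$ for the weight of the set of all positive sides,
and we call $P$ \emph{admissible} if all weights are at most $4$.

\begin{lem}\label{weights}
The polygons in \cref{lamination} have an even number of sides and are admissible.
\end{lem}

\begin{proof}
Orient the sides so that they are tight.
Two adjacent sides are asymptotic, and $u$ is Lipschitz.
Hence both point towards their common vertex or both point away from it,
and $u$ has the same value at their intersections with any horocycle at that vertex.
Thus the vertices are alternately sinks and sources.
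Choose the horocycles on which this value is $0$.
Then $[c]=1$ for all sides.
Since $u$ is $1$-Lipschitz, $[c]\ge1$ for any geodesic $c$ from a source to a sink.
Therefore all weights are at most $1$.
\end{proof}

\section{Cutting admissible polygons}

For geodesics $B,B'$ at distance $2h>0$, we set $D(B,B')=\sinh^2h$.
The \emph{ratio} of an ideal quadrilateral at a side $c$ is $r=1/D(c,c')$,
where $c'$ is the opposite side.
The ratio at the two other sides is $1/r$.
By \eqref{ptolemy}, a quadrilateral is admissible if and only if $1/4\le r\le4$.
Its \emph{width} at a vertex is the length of its intersection with a small horocycle there.

We call an ideal hexagon \emph{special} if a geodesic $c$ cuts it
into ideal quadrilaterals $q$ and $q'$ whose ratios at $c$ satisfy
\[ 4<r\le4.3 \quad\text{and}\quad 1/4\le r'\le2, \]
and if, at both ends of $c$, the width of $q'$ is at most $1.62$ times the width of $q$.
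Our aim is to cut admissible polygons into admissible quadrilaterals and special hexagons.

A \emph{diagonal} of $P$ is a geodesic $c$ which cuts $P$
into two ideal polygons with an even number of sides.
They inherit signs from $P$.
The side $c$ is positive in one of them, $P_c^+$, and negative in the other, $P_c^-$.
We set
\[ \iota^+(c)=I(P_c^+), \qquad \iota^-(c)=1/I(P_c^-), \]
so that $\iota^+(c)=I(P)\iota^-(c)$.
Exchanging the signs if necessary, we assume that $I(P)\ge1$.
We say that an admissible $P$ with $k\ge3$ is \emph{blocked}
if $\iota^+(c)>4$ and $\iota^-(c)>1$ for all diagonals $c$.

\begin{lem}\label{split}
Let $P$ be admissible with $k\ge3$. \\
1) If $P$ is not blocked, then a diagonal cuts $P$ into two admissible polygons. \\
2) If $P$ is blocked and $\iota^-(c)\le4$, then $P_c^-$ is admissible.
\end{lem}

\begin{proof}
Let $c$ be a diagonal and $\epsilon=\pm$.
Sets of sides of $P_c^\epsilon$ which do not contain $c$ are sets of sides of $P$,
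so only the sets $X$ containing $c$ matter.
The weight of such a set is
\begin{equation}\label{subset}
  \iota^\epsilon(c)\Big/\prod\iota^\epsilon(c'),
\end{equation}
where $c'$ runs over the diagonals which cut the polygon spanned by $X$ out of $P_c^\epsilon$.
Here $P_{c'}^\epsilon\subsetneq P_c^\epsilon$.

Suppose that $\iota^\epsilon(c)\le1$ for some $c$ and $\epsilon$,
and choose them with $P_c^\epsilon$ minimal.
By \eqref{subset}, $P_c^\epsilon$ is admissible.
Given a set of sides of $P_c^{-\epsilon}$ containing $c$,
replace $c$ by all sides of $P_c^\epsilon$ of sign $-\epsilon$.
We get a set of sides of $P$, and the weight is multiplied by $1/\iota^\epsilon(c)\ge1$.
Hence $P_c^{-\epsilon}$ is admissible as well.

In the remaining case, all $\iota^\pm(c)$ exceed $1$.
By \eqref{subset}, $P_c^\epsilon$ is then admissible whenever $\iota^\epsilon(c)\le4$.
Since $\iota^-(c)\le\iota^+(c)$, both assertions follow.
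\end{proof}

For a positive side $c$ of $P$, we put $\iota^-(c)=1$.

\begin{lem}\label{far}
Let $P$ be blocked. \\
1) Let $B,B'$ be negative sides and $c,c'$ be the other sides of the quadrilateral they span,
where $c'$ is a diagonal of $P$.
Then $D(B,B')>4\iota^-(c)$.
In particular, $D(B,B')>4$ for any two negative sides. \\
2) If a positive side $A$ and a negative side $B$ are not adjacent, then $D(A,B)>3$.
\end{lem}

\begin{proof}
1) By \eqref{ptolemy},
$D(B,B')=I(P)\iota^-(c)\iota^-(c')=\iota^-(c)\iota^+(c')$.

2) The geodesics $e,e'$ which join opposite vertices of the quadrilateral spanned by $A$ and $B$
are diagonals of $P$.
By the definition of $\iota^+$ and \eqref{ptolemy},
\[ 16<\iota^+(e)\iota^+(e')=I(P)\frac{[e][e']}{[A][B]}\le4(1+D(A,B)). \qedhere \]
\end{proof}

We call a pair of negative sides \emph{short} if $D<4.3$, and we set $R_0=\arcosh4$.

\begin{lem}\label{triple}
If $P$ is blocked, then there are three negative sides, two of which form a short pair,
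and a point of $P$ at the same distance $R\le R_0$ from all three.
\end{lem}

\begin{proof}
Suppose not.
The negative sides $B_1,\dots,B_k$, in cyclic order,
and the common perpendiculars of consecutive ones
bound a right-angled polygon $\Pi$ of area $(k-2)\pi$.
Let $\ell_j$ be the length of its side on $B_j$ and $D_j=D(B_j,B_{j+1})$.
In this proof, \emph{nearest} means nearest among the negative sides.
By \cref{far}, their mutual distances exceed $2h_0$, where $h_0=\arsinh2$.

{\sc Step 1:}
Let $z$ lie on the common perpendicular of $B_j$ and $B_{j+1}$,
and let a third side $B$ be nearest to $z$.
We claim that $d(z,B)>R_0$.
Indeed, $z$ has distance at least $h_0$ from $B_j$ and $B_{j+1}$.
Let $2h$ be the length of the perpendicular
and $A$ be the positive side between $B_j$ and $B_{j+1}$.
The distance between $A$ and the perpendicular is $\arsinh(1/\sinh h)$,
and it is attained at the midpoint of the latter.
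Hence
\[ \sinh d(z,A)\le\cosh(h-h_0)/\sinh h\le1/2. \]
Now $d(A,B)>2\arsinh\sqrt3>2.63$ by \cref{far}, whereas $R_0+\arsinh(1/2)<2.55$.

{\sc Step 2:}
For a pair of negative sides, let $G$ be the set of points of $\Pi$
to which both are nearest, at distance at most $R_0$.
Suppose that the pair is short, at distance $2h$.
Then $G$ contains the midpoint of its common perpendicular.
Otherwise a third side would have distance at most $h$ from this point,
and \eqref{lines} would give $\cosh d\le\sinh^2h<4.3$
for its distance $d$ from one of the two, although $\cosh 2h_0=9$.
Starting at the midpoint, we follow the bisector of the pair into $\Pi$.
Up to distance $R_0$ from the pair, no third side becomes nearest, by our assumption,
and we do not leave $\Pi$, by Step 1.
Thus $G$ extends to distance $R_0$ in both directions,
or in one direction if the two sides are consecutive.

{\sc Step 3:}
From each point $s$ of $\Pi\cap\bigcup B_j$, draw the perpendicular into $\Pi$
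as long as the side containing $s$ is nearest, and let $t(s)$ be its length.
Then
\begin{equation}\label{area}
  \sum\ell_j-0.445\pi(k-2)=\int(1-0.445\sinh t(s))\,ds.
\end{equation}
The integrand is negative where $t>R_0$.
By Step 1, all other perpendiculars end on one of the sets $G$.

Consider a pair with given $D$.
Let $x$ be the distance of $s$ from the foot of their common perpendicular.
By \eqref{lambert}, the perpendiculars from $[0,x]$ to the bisector
sweep out an area $\beta$, where
\[ \sin\beta=\sqrt D\sinh x, \qquad \cosh t\,\cos\beta=\sqrt{1+D}. \]
The corresponding integral over both sides of the pair is
\[ v(\beta)=2\arsinh(\sin\beta/\sqrt D)-0.89\beta. \]
If $D\ge4.3$, then $v\le0.9645\sin\beta-0.89\beta<0.02$.
Since the integrand decreases with $x$,
such a pair contributes at most $0.04$ to \eqref{area},
and at most $0.02$ if its sides are consecutive.
For a short pair, the ends of $G$ at distance $R_0$ have $\beta>0.957$.
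There
\[ v\le2\arsinh(\tfrac12\sin0.957)-0.89\cdot0.957<-0.055<0.02+\log(4/4.3). \]
In either case, the pair $B_j,B_{j+1}$ contributes at most $0.02+\log(D_j/4.3)$.

Two pairs whose sets $G$ have positive length do not cross in the cyclic order.
Hence at most $k-3$ non-consecutive pairs contribute, each at most $0.04$.
With \eqref{caps}, we obtain
\[ 2\log I(P)=\sum\log D_j-\sum\ell_j\ge k\log4.3-(k-2)(0.445\pi+0.06). \]
Since $0.445\pi+0.06<1.4581<\log4.3$, this contradicts $I(P)\le4$.
\end{proof}

\begin{lem}\label{hexagon}
The three sides in \cref{triple} span a special hexagon $H$,
and the components of $P\setminus H$ are admissible.
\end{lem}

\begin{proof}
Call the sides $B_1,B_2,B_3$, and let $D_i=\sinh^2h_i$ belong to the pair without $B_i$.
We may assume that $D_3$ is smallest, so that $4<D_3<4.3$.
Let $2\alpha_i$ be the angles between the three perpendiculars from the given point.
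Then $\alpha_1+\alpha_2+\alpha_3=\pi$ and $1+D_i=\cosh^2R\,\sin^2\alpha_i\le16$, by \eqref{lines}.
Hence the components of $P\setminus H$ are admissible, by Lemmas \ref{far}.1 and \ref{split}.2.

Define $x_i$ by $\sinh x_i=\cos\alpha_i/\sqrt{D_i}$.
By \eqref{lambert}, the right-angled hexagon determined by the $B_i$
has a side of length $x_2+x_3$ on $B_1$, and similarly for $B_2$ and $B_3$.
Hence \eqref{caps} gives
\[ I(H)=f_1f_2f_3, \qquad f_i=\sqrt{D_i}\,e^{-x_i}=\sinh R\,\sin\alpha_i-\cos\alpha_i. \]
Let $q$ be the quadrilateral spanned by $B_1$ and $B_2$,
$q'$ be the rest of $H$, and $c$ be their common side.
Then $r=D_3$ and $r'=D_3/I(H)$.
Since $x_i\le\frac12\max\{\cos\alpha_i,0\}$,
\[ r'\le\tfrac12e^{x_1+x_2+x_3}\le e/2<2. \]
For the lower bound, put $t=\cos\alpha_3$ and $\sigma=\sinh R\,\sin\alpha_3=\sqrt{D_3+t^2}$.
Then $r'=(\sigma+t)/f_1f_2$.
For fixed $\alpha_1+\alpha_2$, the product $f_1f_2$ is largest if $\alpha_1=\alpha_2$.
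Since $\sinh^2R\le15$ and $8+3t\le5\sqrt{4+t^2}\le5\sigma$, we get
\[ f_1f_2\le\big(\sinh R\cos\tfrac{\alpha_3}2-\sin\tfrac{\alpha_3}2\big)^2
   \le8+7t-\sigma\le4(\sigma+t). \]
Thus $r'\ge1/4$.

Finally, move the common vertex of $c$ and $B_1$ to $\infty$,
and let $w$ and $w'$ be the Euclidean widths of $q$ and $q'$.
The common perpendiculars of $B_1$ with $B_2$ and $B_3$
meet $B_1$ at the heights $w\tanh h_3$ and $(w+w')\tanh h_2$, by \eqref{foot}.
Since $h_3\le h_2$,
\[ (w+w')/w\le e^{x_2+x_3}\le e^{2\arsinh(1/2)}<2.62. \]
The other end of $c$ is treated in the same way.
\end{proof}

By induction on $k$, Lemmas \ref{split} and \ref{hexagon} yield

\begin{cor}\label{cut}
Any admissible polygon can be cut along diagonals
into admissible quadrilaterals and special hexagons. \qed
\end{cor}

\section{Estimates on quadrilaterals and hexagons}

For a real function $f$ on a hyperbolic domain, bounded and with bounded gradient, we set
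\[ Q(f)=\int\big(|\nabla f|^2-f^2/4\big). \]
Throughout this section, $1/4.3\le r\le4.3$.
Let $p_r^2=1/(1+r)$ and $q_r^2=r/(1+r)$.
The ideal quadrilateral with vertices $\infty,0,p_r^2,1$ has ratio $r$ at its side $x=0$.
It is invariant under the reflections $\sigma$ in $|z|=p_r$ and $\tau$ in $|z-1|=q_r$,
and
\[ L_r=\{z=x+iy\mid 0<x<1,\ |z|>p_r,\ |z-1|>q_r\} \]
is a fundamental domain for them.
The two circular arcs in $\partial L_r$ form the \emph{floor},
and the arc on $|z|=p_r$ is the \emph{neck}.
The height of the floor lies between $p_rq_r>1/e$ and $1$.

On $L_r$, write $f=\sqrt y\,\phi$,
and let $a(y)=\int_0^1\phi\,dx$ be the \emph{mean} at height $y\ge1$.
Integration by parts in $y$ gives
\begin{equation}\label{form}
  Q(f)=\int y|\nabla\phi|^2\,dx\,dy-\frac12\int_{\rm floor}\phi^2\,dx
  =C+N_1^\infty+\int_1^\infty ya'(y)^2\,dy,
\end{equation}
where the gradient of $\phi$ is Euclidean and
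\[ C=\int_{y<1}y|\nabla\phi|^2-\frac12\int_{\rm floor}\phi^2\,dx, \qquad
   N_s^t=\int_{s<y<t}y|\nabla(\phi-a)|^2. \]
We set $F=C+N_1^\infty$ and $F_0=C+N_1^3$.
These forms do not change if we modify $a$ on $(1,\infty)$,
and we consider them for all $\phi$ for which they are finite.

\begin{lem}\label{basic}
1) We have $F_0(\phi)\ge-a(1)^2+\frac23N_1^3(\phi)$. \\
2) If $\phi$ vanishes on the floor, then $F_0(\phi)\ge a(1)^2$. \\
3) There is a function $\tilde\phi$, equal to $\phi$ for $y\le1$ and independent of $x$ for $y\ge3$,
with $F(\tilde\phi)\le F_0(\phi)+5\cdot10^{-5}N_1^3(\phi)$.
\end{lem}

\begin{proof}
In the variable $\log y$, a vertical segment from the floor to height $1$ has length $l<1$.
Its contribution to $C$ is at least $-\phi(x,1)^2/(2-l)\ge-\phi(x,1)^2$,
and at least $\phi(x,1)^2$ if $\phi$ vanishes at its lower end.
This proves 2).

Expand $\phi-a$ in the modes $\psi(y)\cos kx$, where $k=\pi,2\pi,\dots$.
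The energy $\int_1^3y(\psi'^2+k^2\psi^2)\,dy$ is at least $k\tanh(2k)\psi(1)^2\ge3\psi(1)^2$,
and 1) follows.
For 3), replace $\psi$ by the minimizer of this energy with the same value at $1$,
say $\psi(1)=1$.
It is positive and decreasing, with $\psi'(3)=0$ and $\psi''\ge k^2\psi$.
Hence $\psi(3)\le1/\cosh2k$.
Now subtract $\psi(3)\sinh k(y-1)/\sinh2k$ and extend by zero.
The subtracted function is energy orthogonal to the minimizer,
and its energy is at most $3k\coth(2k)/\cosh^22k$.
The relative increase is at most $3/\sinh^22\pi<5\cdot10^{-5}$.
\end{proof}

For $r=2$ and $r=4$, let $h=\sqrt y\,\phi_*$ be the eigenfunction from \cref{eisenstein},
with mean $\alpha+\beta\log y$.
Let $\nu$ be the inner unit normal along the neck.
By Green's formula, the bilinear form of $F$ satisfies
$F(\phi_*,\phi)=\beta a(1)-\int_{\rm neck}f\,\partial_\nu h$.
Now $\phi-a(1)\phi_*/\alpha$ has mean zero at height $1$,
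so that $F$ is non-negative on it, by \cref{basic}.1.
Since $h$ vanishes on the neck, we conclude that, for any $\phi$,
\begin{equation}\label{green}
  F(\phi)\ge\frac\beta\alpha\,a(1)^2-\frac{2a(1)}\alpha\int_{\rm neck}f\,\partial_\nu h.
\end{equation}

\begin{lem}\label{thick}
Suppose that $\phi$ vanishes on the neck. \\
1) If $r\le4$, then $F(\phi)\ge0$. \\
2) If $r\le2$, then $F(\phi)\ge a(1)^2/2.32$.
\end{lem}

\begin{proof}
Let $r_0=4$ in 1) and $r_0=2$ in 2).
For $r=r_0$, the assertions follow from \eqref{green}.
Let $r<r_0$ and $\xi=q_{r_0}/q_r>1$.
The map $z\mapsto1+(z-1)/\xi$ takes $L_{r_0}$ to a domain $L'$ of width $1/\xi$
which shares the side $x=1$ and the circle $|z-1|=q_r$ with $L_r$.
The circles containing the two necks are both orthogonal to this circle,
and the one of $L'$ lies inside $|z|=p_r$.
Extend $\phi$ by zero to $|z|<p_r$.
Then the middle expression in \eqref{form} is the sum of the same expression for $L'$
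and of $\int y|\nabla\phi|^2$ over the strip $0<x<1-1/\xi$,
on whose floor $\phi$ vanishes.

By density, we may assume that $\phi$ is independent of $x$ for $y\ge Y$.
For 1), take $a$ constant on $[1,\infty)$ and discard the strip.
For 2), let $a(1)=1$ and take $a(y)=1+\alpha^{-1}\log y$ on $[1,Y]$, constant above $Y$.
The case $r=r_0$ on $L'$ and integration along vertical lines in the strip give
\[ F(\phi)+\frac{\log Y}{\alpha^2}
   \ge a(Y)^2\Big(\frac{1/\xi}{\alpha+\log\xi Y}+\frac{1-1/\xi}{1+\log Y}\Big)
   \ge\frac{a(Y)^2}{\alpha+\log Y}. \]
In the last step we used the convexity of $1/t$,
together with $\log\xi\le\xi-1$ and $\alpha\ge2$.
Thus $F(\phi)\ge1/\alpha$.
\end{proof}

\begin{lem}\label{thin}
Suppose that $4<r\le4.3$, that $\phi$ vanishes on the neck,
and that $\phi$ is independent of $x$ for $y\ge3$.
Then $F(\phi)\ge-a(1)^2/21$.
\end{lem}

\begin{proof}
Taking $a(y)=a(1)(1-\frac1{21}\log y)$ on $[1,e^{21}]$, we see that it suffices to prove
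$Q(f)\ge0$ for $f$ vanishing on the neck and for $y\ge e^{21}$.

The neck of $L_r$ has length $T_r=\arsinh(1/\sqrt r)$.
Double the quadrilateral of ratio $4$ to a four-punctured sphere,
and insert a flat cylinder of height $2b$ along the closed geodesic made of the four necks.
This preserves all reflections.
Hence $L_4$, with a flat rectangle of height $b$ attached to its neck,
is conformally equivalent to $L_{r(b)}$, where $r(b)$ is continuous and $r(0)=4$.
By \cref{graft}, $T_{r(b)}\le\pi T_4/(\pi+2b)$.
Since $T_4/T_{4.3}<1.0343$, we have $r=r(b)$ for some $b\le0.054$.

We transplant $f$ to the union of $L_4$ and the rectangle.
The Dirichlet integral is unchanged, and $\int f^2$ does not decrease, again by \cref{graft}.
Hence it suffices to show that the transplanted function has $Q\ge0$.
By the Schwarz lemma for the punctured disc $\{y>1\}/2\mathbb Z$,
a point at height $y>2$ in $L_4$ has height at least $y-1$ in $L_r$.
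Thus $f$ now vanishes for $y\ge e^{21}+1$ and on the far edge of the rectangle.
The rectangle contributes at least
$\frac12\cot(b/2)\int_{\rm neck}f^2\ge18.5\int_{\rm neck}f^2$.
By \eqref{form} and \eqref{green}, with $\alpha=1$ and $\beta=0$, the total is at least
\[ a(1)^2\Big(\frac1{21.01}-\frac1{18.5}\int_{\rm neck}(\partial_\nu h)^2\Big), \]
where $a$ and the neck now refer to $L_4$.
It remains to bound the integral by $0.87$.

On the neck, $y^2=1/5-x^2$ with $0\le x\le1/5$, and $\phi_*=0$.
Therefore
\[ \int_{\rm neck}(\partial_\nu h)^2=5^{-3/2}\int_0^{1/5}(\partial_y\phi_*)^2\,\frac{dx}y
   \le0.0415\max(\partial_y\phi_*)^2. \]
We differentiate the series \eqref{maass}.
Since $\log K_1$ is convex and decreasing,
the function $\log K_1(\pi y)-\pi^2x^2/2$ is convex in $x^2$ along the neck.
From $K_1(\pi/\sqrt5)<0.319$ and $K_1(2\pi/5)<0.3982$, we get
\[ 0<K_1(\pi y)\cos\pi x\le K_1(\pi y)e^{-\pi^2x^2/2}<0.327. \]
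The next non-zero coefficients are $c_4=c_5=c_9=1$.
From $K_1(8\pi/5)<0.00394$ and $K_1(2\pi)<0.001$, we get
$\sum_{m\ge2}mc_mK_1(2\pi m/5)<0.021$.
Hence $|\partial_y\phi_*|<13.06\cdot0.348<4.55$, and the integral is less than $0.86$.
\end{proof}

We apply Lemmas \ref{thick} and \ref{thin} to the function $\tilde\phi$ from \cref{basic}.3
and estimate $N_1^3$ by \cref{basic}.1.
This costs at most $0.0002\,a(1)^2$.
Thus, if $\phi$ vanishes on the neck, then
\begin{equation}\label{three}
  F_0(\phi)\ge\begin{cases}
  a(1)^2/2.33 &\text{if $r\le2$}, \\
  -0.0002\,a(1)^2 &\text{if $r\le4$}, \\
  -0.0479\,a(1)^2 &\text{if $r\le4.3$}.
  \end{cases}
\end{equation}

Now let $f$ be a function on the whole quadrilateral.
For signs $\epsilon,\epsilon'$, let $f_{\epsilon\epsilon'}$ be the restriction of
\[ \tfrac12(f+\epsilon f\circ\sigma+\epsilon'f\circ\tau+\epsilon\epsilon'f\circ\sigma\tau) \]
to $L_r$, and let $a_{\epsilon\epsilon'}$ be the corresponding mean at height $1$.
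Then $Q(f)=\sum Q(f_{\epsilon\epsilon'})$.
The function $f_{-+}$ vanishes on the neck and $f_{--}$ on the whole floor.
The function $f_{+-}$ vanishes on the other arc of the floor,
which is the neck of $L_{1/r}$ after the substitution $x\mapsto1-x$.
We say that $f$ is \emph{balanced} if $a_{++}=0$.
This is one linear condition.
A function on a special hexagon is \emph{balanced} if it is balanced on $q$ and on $q'$.

\begin{lem}\label{poincare}
If $f$ is a balanced function on an admissible quadrilateral or on a special hexagon,
then $Q(f)\ge0$.
If $Q(f)=0$, then $f$ vanishes on a non-empty open set.
\end{lem}

\begin{proof}
{\sc Case 1:} The polygon is an admissible quadrilateral.
By Lemmas \ref{basic} and \ref{thick}, $F\ge0$ for all four functions $f_{\epsilon\epsilon'}$.
Hence $Q(f)\ge0$.
If equality holds, then their means are constant on $[1,\infty)$,
and therefore zero since $f$ is bounded.
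Then $N_1^\infty=0$ by \cref{basic}.1, and $f$ vanishes for $y>1$.

{\sc Case 2:} The polygon is a special hexagon $q\cup q'$.
We normalize both quadrilaterals so that $c$ is the side $x=0$, with the same end at $\infty$.
From now on, primes refer to $q'$.
Let $T$ be the sum of $N_3^\infty+\int_1^\infty y(da/dy)^2dy$
over the eight functions $f_{\epsilon\epsilon'}$ and $f'_{\epsilon\epsilon'}$.
By orthogonality, $T$ is also the sum of the same expressions for $f$
over the eight cusps of $q$ and $q'$, each scaled to width $1$.
By \cref{basic} and \eqref{three},
\begin{equation}\label{hex}
  Q(f)\ge\cP-0.0479\,a_{-+}^2-0.0002\,(a'_{+-})^2,
\end{equation}
where
\[ \cP=T+a_{--}^2+(a'_{--})^2+\big(a_{+-}^2+(a'_{-+})^2\big)/2.33. \]
We use the continuity of $f$ across $c$ to bound the two negative terms by $\cP$.

Let $v_1^2\ge v_2^2$ be the quotients of the widths of $q'$ and $q$ at the two ends of $c$,
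where we may assume that $v_1$ belongs to $\infty$.
By \eqref{widths} and the definition of special hexagons,
\[ v_1^2\le1.62, \qquad 0.485\le V:=v_1v_2=\sqrt{(1+r')/(1+r)}<1. \]
Let $A_i$ and $A_i'$ be the means at height $1$ in the normalized cusps of $q$ and $q'$
at the $i$-th end.
We claim that $e_i=v_iA_i-A_i'$ satisfies $e_i^2\le Z_iT_i$,
where $T_i$ is the part of $T$ from these two cusps and
\begin{equation}\label{zi}
  Z_i=1.34(1+\omega)+\omega\log^+\omega+\log^+(1/\omega), \qquad \omega=v_i^2.
\end{equation}
To see this, let the two cusps occupy $0<x<1$ and $-\omega<x<0$, and write $f=\sqrt y\,\phi$.
Let $a(y)$ and $\hat a(y)$ be the averages of $\phi$ over these intervals,
and put $y_0=3\max\{1,\omega\}$.
Then $e_i=v_i(a(1)-\hat a(\omega))$ and
\[ T_i\ge\int_1^\infty y\Big(\frac{da}{dy}\Big)^2dy
   +\omega\int_\omega^\infty y\Big(\frac{d\hat a}{dy}\Big)^2dy
   +\int_{y>y_0}y\,\phi_x^2\,dx\,dy. \]
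For $y\ge y_0$, we have $(a-\hat a)^2\le\frac13(1+\omega)\int\phi_x^2\,dx$.
Write
\[ a(1)-\hat a(\omega)=(a(1)-a(y))+(a(y)-\hat a(y))+(\hat a(y)-\hat a(\omega)), \]
and average with respect to $\log y$ over $[y_0,y_0\sqrt e\,]$.
The Cauchy--Schwarz inequality gives $e_i^2\le ZT_i$ with
\[ Z=\omega\Big(\log y_0+\frac16\Big)+\frac{2\omega(1+\omega)}{3y_0^2}
   +\Big(\log\frac{y_0}\omega+\frac16\Big). \]
Since $\log3+1/6+2/27<1.34$, this proves the claim.

As $f$ is balanced, we have $A_{1,2}=\frac12(a_{+-}\pm(a_{-+}+a_{--}))$, and likewise for $q'$.
With $s=(v_1+v_2)/2$ and $d=(v_1-v_2)/2$, it follows that
\begin{align}
  s\,a_{-+}&=-s\,a_{--}-d\,a_{+-}+a'_{-+}+a'_{--}+e_1-e_2, \label{first} \\
  a'_{+-}&=s\,a_{+-}+d\,(a_{-+}+a_{--})-e_1-e_2. \label{second}
\end{align}
Note that $s^2=V+d^2$, $v_1^2+v_2^2=2V+4d^2$, and $-2\log V\le1.45$.
By \eqref{zi}, \eqref{first}, and the Cauchy--Schwarz inequality,
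\begin{align*}
  s^2a_{-+}^2&\le(s^2+2.33d^2+3.33+Z_1+Z_2)\,\cP \\
  &\le(7.46+3.68V+8.69d^2+X)\,\cP,
\end{align*}
where $X=(1+v_1^2)\log^+v_1^2$.
The last bracket is at most $20.3s^2$, that is,
\[ 7.46+X\le16.62V+11.61d^2. \]
Indeed, if $v_1\le1$, then $X=0$ and $16.62V>8$.
If $v_1>1$, then $X<1.27$ and $2d\ge1-V$,
so that the right hand side is at least $16.62V+2.9(1-V)^2>8.8$.
Hence $a_{-+}^2\le20.3\,\cP$.

Next, $s<1.28$, $d<0.45$, and $Z_1+Z_2<9$.
Therefore \eqref{second} gives $|a'_{+-}|\le8\sqrt{\cP}$.
From \eqref{hex} we now get
\[ Q(f)\ge(1-0.0479\cdot20.3-0.0002\cdot64)\,\cP\ge0.01\,\cP\ge0. \]
If $Q(f)=0$, then $T=0$, and $f$ vanishes for $y>3$ as in Case 1.
\end{proof}

\section{End of proof of \cref{main}}

\begin{proof}[Proof of \cref{main}]
Geodesic laminations of $S$ have measure zero.
By Lemmas \ref{lamination} and \ref{weights} and \cref{cut},
$S$ is therefore, up to a set of measure zero,
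the disjoint union of open admissible quadrilaterals and special hexagons.
A quadrilateral has area $2\pi$, and $S$ has area $2\pi(2g-2)$.
Counting each hexagon as two, there are exactly $2g-2$ quadrilaterals.

Over each of the polygons, choose a parallel unitary frame of $E$.
Then a section $f$ of $E$ is given by $n$ complex functions there.
The requirement that their real and imaginary parts be balanced on all polygons
consists of $(2g-2)n$ complex linear conditions.

Suppose that $\lambda_{(2g-2)n}(E)\le1/4$.
Then some linear combination $f\ne0$ of eigensections with small eigenvalues
satisfies these conditions, and
\[ \int_S\big(|\nabla f|^2-|f|^2/4\big)\le0. \]
This integral is the sum of the values of $Q$ on the real and imaginary parts
of the components of $f$ over the polygons.
By \cref{poincare}, all these values are zero,
and each of these functions vanishes on a non-empty open set.
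Since $f$ is real analytic, we get $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of \cref{cover}]
Functions on $S'$ are sections of the flat bundle over $S$
associated with the permutation representation on a fiber.
For 1), apply \cref{main} to the complement of the constants, which has rank $d-1$.
For 2), note that the multiplicity of an irreducible representation of $G$ of dimension $n$
in the sum of the small eigenspaces of $S'$
is the number of small eigenvalues of a flat unitary bundle of rank $n$ over $S$.
Hence it is at most $(2g-2)n$, which is its multiplicity in $\C[G]^{2g-2}$.
\end{proof}

\appendix
\section{On hyperbolic polygons and Eisenstein series}\label{app}

We list the classical results used above.
For the trigonometric formulas, see Chapter 2 of \cite{Bu2} and \cite{Pe}.

If an ideal quadrilateral has sides $c,B,c',B'$ in cyclic order,
and $e,e'$ join its opposite vertices, then
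\begin{equation}\label{ptolemy}
  D(B,B')=\frac{[c][c']}{[B][B']}=\frac1{D(c,c')}, \qquad [e][e']=[c][c']+[B][B'].
\end{equation}
Let $c$ be the imaginary axis and $c'$ be the geodesic with ends $0<x_1<x_2$,
at distance $2h$ from $c$.
Then $\sinh^2h=x_1/(x_2-x_1)$, and their common perpendicular meets $c$ at the height
\begin{equation}\label{foot}
  \sqrt{x_1x_2}=x_2\tanh h.
\end{equation}
With respect to horocycles at the ends of $c$ which touch each other,
the product of the two widths of the quadrilateral spanned by $c$ and $c'$ is
\begin{equation}\label{widths}
  x_2/x_1=1+r,
\end{equation}
where $r$ is the ratio at $c$.

Let $B_1,\dots,B_k$, $k\ge3$, be the negative sides of an ideal $2k$-gon $P$,
and let $\ell_j$ be the distance between the feet on $B_j$
of its common perpendiculars with $B_{j-1}$ and $B_{j+1}$.
By \eqref{foot}, the length of the positive side between $B_j$ and $B_{j+1}$
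exceeds the sum of the lengths of the two adjacent rays, taken up to these feet,
by $\log D(B_j,B_{j+1})$.
Hence
\begin{equation}\label{caps}
  2\log I(P)=\sum\log D(B_j,B_{j+1})-\sum\ell_j.
\end{equation}

Consider a quadrilateral with three right angles and area $\beta$.
Let $h$ and $x$ be the lengths of the sides not adjacent to the acute angle
and $t$ be the length of the side opposite to $h$.
Then
\begin{equation}\label{lambert}
  \sin\beta=\sinh h\,\sinh x, \qquad \cosh h=\cosh t\,\cos\beta.
\end{equation}
If a point between two geodesics at distance $d>0$ has distances $t$ and $t'$ from them,
and the perpendiculars from the point enclose the angle $\theta$, then
\begin{equation}\label{lines}
  \cosh d=\sinh t\,\sinh t'-\cosh t\,\cosh t'\cos\theta.
\end{equation}

The next result is a consequence of the Schwarz lemma; see Section 3 of \cite{Mc}.

\begin{thm}\label{graft}
Let $X_t$ be obtained from a hyperbolic surface of finite area
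by inserting a flat cylinder of height $t$ along a simple closed geodesic of length $\ell$.
Then the hyperbolic metric in the conformal class of $X_t$ is at most the glued metric,
and the corresponding closed geodesic has hyperbolic length at most $\pi\ell/(\pi+t)$. \qed
\end{thm}

\begin{lem}\label{eisenstein}
For $r=2$ and $r=4$, there is an eigenfunction $h=\sqrt y\,\phi_*$ of the Laplacian on $\H$
with eigenvalue $1/4$ which is odd under the reflection in the neck of $L_r$
and even under the reflections in the other three sides.
Up to exponentially decreasing terms, $\phi_*$ equals its mean $\alpha+\beta\log y$.
For $r=2$, we have $\beta=1$ and $2<\alpha<2.32$.
For $r=4$,
\begin{equation}\label{maass}
  \phi_*=1+\frac2{\log\frac{1+\sqrt5}2}\sum_{m\ge1}(-1)^mc_mK_0(\pi my)\cos\pi mx,
  \qquad c_m=\sum_{d\mid m}\Big(\frac d5\Big).
\end{equation}
\end{lem}

\begin{proof}
In the coordinate $\zeta=(1-\bar z)/2$, the vertical sides of $L_r$
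are $\operatorname{Re}\zeta=0$ and $\operatorname{Re}\zeta=1/2$.

For $r=4$, the two arcs lie on $|\zeta|^2=1/5$ and $|\zeta-1/2|^2=1/20$.
The function $h$ given by \eqref{maass} is a multiple of Maass' wave form
for the zeta function of $\mathbb Q(\sqrt5)$ \cite{Ma}.
It is invariant under $\zeta\mapsto-\bar\zeta$ and $\zeta\mapsto-1/(5\zeta)$
and transforms under $\Gamma_0(5)$ by the Legendre symbol of the lower right entry.
Hence it is even under the reflection in the first circle.
The product of the reflections in the two circles is $\zeta\mapsto(2\zeta-1)/(5\zeta-2)$,
which changes the sign of $h$.

For $r=2$, the arcs lie on $|\zeta|^2=1/6$ and $|\zeta-1/2|^2=1/12$.
Let $\mathcal E$ be the completed Eisenstein series of the modular group at $s=1/2$.
Its constant term is $\sqrt\eta\,(\log\eta+\gamma-\log4\pi)$,
where $\eta=\operatorname{Im}\zeta$ and $\gamma$ is Euler's constant;
see Chapter 3 of \cite{Iw}.
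Up to $\zeta\mapsto-\bar\zeta$, the reflections in the two circles
are the Atkin--Lehner involutions $W_6$ and $W_3$ of $\Gamma_0(6)$.
The function
$\mathcal E(\zeta)-\mathcal E(2\zeta)-\mathcal E(3\zeta)+\mathcal E(6\zeta)$
is even under $W_6$ and odd under $W_3$.
Since $\eta=y/2$, a multiple of it has $\beta=1$ and
\[ \alpha=\gamma-\log8\pi+\frac{\sqrt2\log2}{\sqrt2-1}+\frac{\sqrt3\log3}{\sqrt3-1}
   =2.3189\dots. \qedhere \]
\end{proof}

\end{document}
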